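\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{fullpage}

\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\M{M}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Irr{Irr}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\coker{coker}

\newcommand\ZZ{{\mathbb Z}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\CC{{\mathbb C}}
\newcommand\FF{{\mathbb F}}
\newcommand\CE{\mathcal E}
\newcommand\CO{\mathcal O}
\newcommand\g{\mathfrak g}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\fk{\mathfrak k}
\newcommand\fsl{\mathfrak{sl}}
\newcommand\sub{\subseteq}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
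\newtheorem{ques}[equation]{Question}

\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title{Counting irreducible representations of $\SL_n(\ZZ_p)$ and
$\SL_n(\ZZ)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n \ge 3$. We prove that $\SL_n(\ZZ)$ has $O(N^{1+\epsilon})$
irreducible complex representations of dimension at most $N$, for every
$\epsilon > 0$. The exponent $1$ is the best one that is valid for all
$n$; the previous bound was $2$. We also show that the degree of
representation growth of $\SL_n(\ZZ)$ lies between $\frac14$ and
$\frac12 + \frac1n + \frac1{n-1}$, and that the degree for
$\SL_n(\ZZ_p)$ lies between $\frac14$ and $\frac12 + \frac1n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group and let $R_N(G)$ be the number of its irreducible
complex representations of dimension at most $N$, taken up to
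isomorphism, and continuous if $G$ is profinite. The \emph{degree of
representation growth}
\[
\alpha(G) = \limsup_{N \to \infty} \frac{\log R_N(G)}{\log N}
\]
is the abscissa of convergence of $\zeta_G(s) = \sum_\rho (\dim
\rho)^{-s}$. Throughout, $\CO$ is the ring of integers of a finite
extension of $\QQ_p$. A.~Lubotzky and B.~Martin \cite{LM} showed that
$\alpha$ is finite for $\SL_n(\CO)$, and for $\SL_n(\ZZ)$ when $n \ge 3$.
Few values are known. For $\SL_n(\CO)$ with $n = 2,3,4$ one obtains $1$,
$\frac23$, $\frac12$, by work of A.~Jaikin-Zapirain \cite{JZ}, of N.~Avni,
B.~Klopsch, U.~Onn and C.~Voll \cite{AKOV}, and of M.~Zordan \cite{Zo},
with some restrictions on $p$. Further, $\alpha(\SL_3(\ZZ)) = 1$ by
\cite{AKOV}.

For general $n$, M.~Larsen and A.~Lubotzky \cite{LL} proved that these
degrees are at least $\frac1{15}$, and A.~Aizenbud and N.~Avni
\cite{AA1,AA2} found the first upper bound independent of $n$, namely
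$22$. This was lowered to $\alpha(\SL_n(\CO)) < 2$ and
$\alpha(\SL_n(\ZZ)) \le 2$ by N.~Budur \cite{Bu} and by Budur and Zordan
\cite{BZ}; see \cite{HSS} for other semisimple groups. To our knowledge
these are the best upper bounds to date, and they leave the following
question open.

\begin{ques} \label{Q:growth}
What is the optimal upper bound, independent of $n$, for
$\alpha(\SL_n(\CO))$? What is it for $\alpha(\SL_n(\ZZ))$, where
$n \ge 3$?
\end{ques}

By the next two theorems, together with the known values for $\SL_2(\CO)$
and $\SL_3(\ZZ)$, the answer is $1$ in both cases.

\begin{thm} \label{thm:local}
For every $n \ge 2$ and every $\CO$ we have
\[
\frac14 \le \frac{\lfloor n^2/4 \rfloor}{n^2-1} \le \alpha(\SL_n(\CO))
\le \frac12 + \frac1n .
\]
\end{thm}

\begin{thm} \label{thm:global}
For every $n \ge 3$ we have
\[
\frac14 \le \alpha(\SL_n(\ZZ)) \le
\min\Big\{1,\ \frac12 + \frac1n + \frac1{n-1}\Big\}.
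\]
In particular, the representation growth of $\SL_n(\ZZ)$ is sublinear for
$n \ge 5$.
\end{thm}

Let us explain why a new approach is needed. The upper bounds in
\cite{AA1,AA2,Bu,BZ,HSS} come from Frobenius' formula, which expresses
$\zeta_G(2g-2)$ in terms of homomorphisms from a surface group of genus
$g$ to $G$. The smallest positive argument accessible in this way is
$s = 2$. We estimate the sizes of adjoint orbits directly, which makes
sense for all real $s$.

To do so we view matrices as modules, as in work of S.~M.~Goodwin and G.~R\"ohrle \cite{GR} on
conjugacy classes in unipotent radicals, which builds on \cite{HR}. They
regard a block triangular matrix as a filtered module. Its centralizer is
then an automorphism group, whose order is read off from $\Hom$-spaces,
and orbits are counted by summing ratios of centralizer orders. In
\cite{GR} there are only finitely many indecomposable modules, and the
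count is exact. The modules arising here cannot be classified, but two
filtrations of them give lower bounds for orbit sizes, see Propositions
\ref{prop:image} and \ref{prop:flag}. These are enough to sum over all
triangular matrices, and resolution of singularities then takes care of
the others. Centralizers of the shape found in \cite{GR}, a product of
general linear groups extended by a $p$-group, are used again in Section
\ref{sec:global} to pass from $\ZZ_p$ to $\ZZ$.

\smallskip

The upper bounds are the main new results. The lower bound is easier, and
the family of matrices behind it is close to the block matrices used in
\cite{LL}. It shows that the formula $2/n$, which fits the three known
local values, fails for all $n \ge 8$. We do not determine the degrees for
individual $n$, nor their limit as $n \to \infty$; see Remark
\ref{rem:limit}. Our method says nothing about local fields of positive
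characteristic.

\section{Translation to module theory} \label{sec:translation}

In this section we express $\alpha(\SL_n(\CO))$ in terms of endomorphism
rings of certain $\CO[x]$-modules, and we bound the lengths of these
rings.

\smallskip

Let $F$ be the field of fractions of $\CO$, let $\pi$ be a uniformizer,
and put $q = |\CO/\pi\CO|$, so that $|\pi| = q^{-1}$. We write $\ell$ for
the length of an $\CO$-module, and set $L = \CO^n$ and $M = \M_n(\CO)$.
Let $\g$ be the quotient of $\M_n$ by the scalar matrices. It has
dimension $d = n^2-1$, and the trace form identifies it with the dual of
$\fsl_n$. Haar measures on spaces of matrices are normalized so that the
integral points have volume $1$. Fix a character $\psi$ of $F$ that is
trivial on $\CO$ but not on $\pi^{-1}\CO$.

For $B \in \M_n(F)$ we define
\[
\CE(B) = \{X \in M \mid [B,X] \in M\}, \qquad D(B) = \ell(M/\CE(B)).
\]
Thus $\CE(B)$ is the radical of the alternating form
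$(X,Y) \mapsto \psi(\tr(B[X,Y]))$ on $M$. The integer $D(B)$ depends only
on $B$ modulo $M + F$, and is invariant under conjugation by
$\GL_n(\CO)$. The definition of $D$ and the following lemma are valid over
any discrete valuation ring.

\begin{lem} \label{L:basic}
The integer $D(B)$ is even, and is the largest pole order of a minor of
$\ad B$, the empty minor $1$ included. If $B \notin M + F$, then
$D(B) \ge 2(n-1)$.
\end{lem}

\begin{proof}
By definition $D(B)$ is the sum of the pole orders of the non-integral
elementary divisors of $\ad B$. These occur in pairs, as the trace form
turns $\ad B$ into an alternating matrix. If $B \notin M+F$, then after
subtracting a scalar we have $B = \pi^{-r}A$, with $r \ge 1$ and $A \in M$
not scalar modulo $\pi$. The reduction of $\CE(B)$ lies in the centralizer
of the reduction of $A$, and this centralizer has codimension at least
$2(n-1)$.
\end{proof}

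For real $\sigma$ we put
\[
Z_F(\sigma) = \int_{\g(F)} q^{-\sigma D(B)}\,dB
 = \sum_{B \in \g(F)/\g(\CO)} q^{-\sigma D(B)} .
\]
The next statement is a standard consequence of the orbit method.

\begin{prop} \label{prop:orbit}
The number $\alpha(\SL_n(\CO))$ is the infimum of the $s > 0$ for which
$Z_F(1+s/2)$ is finite.
\end{prop}

\begin{proof}
Passing to an open subgroup does not change $\alpha$, see \cite{LM,LL}.
Let $\fk = \pi^m\fsl_n(\CO)$ and $K = \exp \fk$, with $m$ large. By
\cite{Ho} and \cite[\S 2]{JZ},
\[
\zeta_K(s) = \sum_\omega [\fk : \fk_\omega]^{-1-s/2},
\]
where $\omega$ runs over the characters of $\fk$ and $\fk_\omega$ is the
radical of $(X,Y) \mapsto \omega([X,Y])$. These characters are the maps
$X \mapsto \psi(\tr BX)$ for $B \in \g(F)/\pi^{-m}\g(\CO)$. As
$\fsl_n(\CO) + \CO$ has finite index in $M$, the index
$[\fk : \fk_\omega]$ equals $q^{D(\pi^{2m}B)}$ up to a bounded factor. So
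$\zeta_K(s)$ and $Z_F(1+s/2)$ converge together.
\end{proof}

Given $B$, choose $r$ such that $A = \pi^rB$ lies in $M$. Let $I$ be the
$\CO[x]$-module $L/\pi^rL$ on which $x$ acts as $A$. Then
$\End_{\CO[x]}(I) = \CE(B)/\pi^rM$, so
\begin{equation} \label{e:end}
D(B) = rn^2 - \ell(\End_{\CO[x]}(I)).
\end{equation}
Let $\lambda = \lambda(B) = (\lambda_1 \ge \dots \ge \lambda_n \ge 0)$ be
the type of the finite $\CO$-module $(BL+L)/L$. The Smith normal form of
$A$ shows that, as $\CO$-modules,
\begin{equation} \label{e:smith}
xI \cong \bigoplus_i \CO/\pi^{\lambda_i}\CO, \qquad
\ker x \cong \coker x \cong \bigoplus_i \CO/\pi^{r-\lambda_i}\CO .
\end{equation}
We write
\[
|\lambda| = \sum_i \lambda_i, \qquad
\Delta(\lambda) = \sum_{i,j=1}^n |\lambda_i - \lambda_j| .
\]
Our first estimate comes from the submodule $xI$.

\begin{prop} \label{prop:image}
For all $B \in \M_n(F)$ we have $D(B) \ge \Delta(\lambda(B))$.
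\end{prop}

\begin{proof}
Restriction to $xI$ gives an exact sequence
\[
0 \to \Hom_\CO(\coker x, \ker x) \to \End_{\CO[x]}(I) \to \End_\CO(xI).
\]
By \eqref{e:smith} the outer terms have lengths
$\sum_{i,j} (r - \max(\lambda_i,\lambda_j))$ and
$\sum_{i,j} \min(\lambda_i,\lambda_j)$. Their sum is
$rn^2 - \Delta(\lambda)$, and we apply \eqref{e:end}.
\end{proof}

The second estimate comes from a full flag of submodules. Let $\fb$ be the
space of upper triangular $n \times n$ matrices.

\begin{prop} \label{prop:flag}
Let $B \in \fb(F)$ have diagonal entries $b_1,\dots,b_n$. Then
\[
D(B) \ge \sum_{i=1}^n |\lambda(B-b_i)| \qquad\text{and}\qquad
\prod_{i<j} |b_i-b_j| \le q^{D(B)/2}.
\]
\end{prop}

\begin{proof}
The module $I$ has a filtration with quotients
$I_i = \CO[x]/(\pi^r, x - \pi^rb_i)$ for $i = 1,\dots,n$. Hence
$\ell(\End_{\CO[x]}(I)) \le \sum_i \ell(\Hom_{\CO[x]}(I_i,I))$. Now
$\Hom_{\CO[x]}(I_i,I)$ is the kernel of $x - \pi^rb_i$ on $I$, which has
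length $rn - |\lambda(B-b_i)|$. The first inequality follows from
\eqref{e:end}.

The eigenvalues of $\ad B$ are the $b_i - b_j$. So the largest absolute
value of a coefficient of its characteristic polynomial is
$\prod_{i,j}\max(1,|b_i-b_j|)$. These coefficients are sums of minors, up
to sign, and the second inequality follows from Lemma \ref{L:basic}.
\end{proof}

\section{Proof of Theorem \ref{thm:local}} \label{sec:local}

We keep the notation of the previous section and put
\[
\sigma_n = \frac54 + \frac1{2n}.
\]
We begin by measuring the triangular matrices with a given $\lambda$. The
following lemma is a crude form of the usual estimate for the Satake
transform, cf.\ \cite[Ch.~V]{Mac}.

\begin{lem} \label{L:volume}
The set of $B \in \fb(F)$ with $\lambda(B) = \lambda$ has volume at most
$2^{n|\lambda|}q^{e(\lambda)}$, where
\[
e(\lambda) = \frac{n+1}2\,|\lambda| + \frac14\,\Delta(\lambda).
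\]
\end{lem}

\begin{proof}
Let $F^j \sub F^n$ be the span of the first $j$ basis vectors. For
lattices $L' \sub L''$ put
\[
w(L',L'') = \prod_{j=1}^n [L'' \cap F^j : L' \cap F^j].
\]
This is multiplicative along chains of lattices. A matrix $B$ is upper
triangular and maps $L$ into $L'' \supseteq L$ exactly when its $j$th
column lies in $L'' \cap F^j$ for all $j$. So the volume in question is at
most $\sum w(L,L'')$, the sum being over all $L''$ with $L''/L$ of type
$\lambda$.

First fix $L'$ and consider the lattices $L'' \supseteq L'$ with
$L''/L' \cong \FF_q^k$. They correspond to the $k$-dimensional subspaces
$W$ of $\pi^{-1}L'/L'$. The $F^j$ induce a full flag $(V_j)$ in this
space, and $[L'' \cap F^j : L' \cap F^j] = |W \cap V_j|$. Consider the
Schubert cell on which $\dim(W \cap V_j)$ jumps at $j_1 < \dots < j_k$. It
has $q^{\sum j_a - k(k+1)/2}$ points, and on it
$w(L',L'') = q^{\sum(n+1-j_a)}$. Therefore
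\begin{equation} \label{e:step}
\sum_{L''} w(L',L'') = \binom nk q^{(n+1)k/2 + k(n-k)/2}.
\end{equation}

Now let $k_t$ be the number of parts of $\lambda$ that are at least $t$.
If $L''/L$ has type $\lambda$, then the lattices $L'' \cap \pi^{-t}L$ form
a chain from $L$ to $L''$ with quotients $\FF_q^{k_t}$, for
$t = 1,\dots,\lambda_1$. We apply \eqref{e:step} to each step, and use
$\binom nk \le 2^n$, $\sum_t k_t = |\lambda|$ and
$2\sum_t k_t(n-k_t) = \Delta(\lambda)$.
\end{proof}

Let $\g(F)^{\mathrm{spl}}$ be the open subset of $\g(F)$ given by the
matrices with $n$ distinct eigenvalues in $F$.

\begin{prop} \label{prop:split}
Let $\sigma > \sigma_n$ and suppose that $q^{\sigma-\sigma_n} > 2$. Then
$q^{-\sigma D}$ is integrable over $\g(F)^{\mathrm{spl}}$.
\end{prop}

\begin{proof}
A matrix with $n$ distinct eigenvalues in $F$ stabilizes $n!$ full flags,
and $\GL_n(\CO)$ is transitive on the full flags in $F^n$. The map that
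forgets the flag has Jacobian $\det(\ad B \mid \M_n/\fb)$ at $B \in \fb$.
So the integral is a constant multiple of
\[
\int_{\fb(F)/F} q^{-\sigma D(B)} \prod_{i<j}|b_i-b_j|\,dB
\ \le\ \int_{\fb(F)/F} q^{-(\sigma-1/2)D(B)}\,dB ,
\]
where the inequality comes from Proposition \ref{prop:flag}.

We cover the domain by $n$ subsets, the $i$th consisting of those $B$ for
which $|\lambda(B-b_j)|$ is smallest when $j = i$. On the $i$th subset we
use the representatives with $b_i = 0$. For such a representative, with
$\lambda = \lambda(B)$, Propositions \ref{prop:image} and \ref{prop:flag}
give $D(B) \ge \Delta(\lambda)$ and $D(B) \ge n|\lambda|$. Hence
\[
e(\lambda) \le \Big(\frac{n+1}{2n} + \frac14\Big)D(B)
 = \Big(\sigma_n - \frac12\Big)D(B),
\]
and the integrand is at most
$q^{-e(\lambda) - (\sigma-\sigma_n)n|\lambda|}$. Adding an element of
$\CO$ to the entry $b_i$ does not change $\lambda(B)$, so the bound of
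Lemma \ref{L:volume} also holds for volumes in the hyperplane $b_i = 0$.
The last integral is therefore at most
\[
n \sum_\lambda \big(2q^{\sigma_n-\sigma}\big)^{n|\lambda|},
\]
where $\lambda$ runs over the partitions with at most $n$ parts. This sum
is finite.
\end{proof}

We now remove the restrictions on the eigenvalues and on $q$. Let $\omega$
be the volume form on $\g$ given by a basis of $\g(\ZZ)$, and let $\fa$ be
the fractional ideal generated by the minors of $\ad B$, including $1$,
viewed as rational functions on a projective space containing $\g$. By
Hironaka's theorem there is a smooth projective variety $Y$ over $\QQ$,
with a birational morphism to this projective space, such that
\[
\operatorname{div}\omega = \sum_i (\nu_i-1)E_i, \qquad
\fa\cdot\CO_Y = \CO_Y\Big(\sum_i D_iE_i\Big).
\]
Here the $E_i$ are finitely many smooth prime divisors with normal
crossings, and $\CO_Y$ is the structure sheaf. We apply Lemma
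\ref{L:basic} to the generic matrix over the local ring of $E_i$. It shows
that $D_i$ is even, and that either $D_i \ge 2(n-1)$, or $D_i = 0$ and
$E_i$ has its centre in $\g$. In the latter case $\nu_i \ge 1$.

The next corollary is the key step for both theorems. Its proof is the
usual comparison of discrepancies in a finite cover, cf.\
\cite[Prop.~5.20]{KM}.

\begin{cor} \label{cor:data}
We have $\nu_i + \sigma D_i > 0$ for all $i$ and all $\sigma > \sigma_n$.
\end{cor}

\begin{proof}
Adjoin to the function field of $Y$ the eigenvalues of the generic matrix
of trace zero. Let $Y'$ be a smooth projective model of the resulting
field, with a morphism to $Y$. Choose a prime divisor $E'$ of $Y'$ that
dominates $E_i$, and let $e$ be its ramification index. Along $E'$ the
form $\omega$ has order $e\nu_i - 1$, and $\fa$ has a pole of order
$eD_i$.

Choose a smooth closed point $z$ of $E'$ that lies on no other component
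of the divisors of $\omega$ and $\fa$. Then choose a $p$-adic field $F$
over which $z$ is defined and for which $q^{\sigma-\sigma_n} > 2$. Outside
a set of measure zero, $Y'(F)$ maps to $\g(F)^{\mathrm{spl}}$ with fibres
of size at most $n!$. So $q^{-\sigma D}|\omega|$ is integrable on $Y'(F)$,
by Proposition \ref{prop:split}. Near $z$ this measure is a constant times
$|y|^{e(\nu_i+\sigma D_i)-1}$ times Haar measure, where $y$ is a local
coordinate defining $E'$. Hence $\nu_i + \sigma D_i > 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
We compute $Z_F(\sigma)$ on the compact manifold $Y(F)$. In suitable local
coordinates the integrand is bounded by a constant times a product of
factors $|y_i|^{\nu_i+\sigma D_i-1}$. By Corollary \ref{cor:data},
$Z_F(\sigma)$ is finite for $\sigma > \sigma_n$. Proposition
\ref{prop:orbit} now gives
$\alpha(\SL_n(\CO)) \le 2(\sigma_n-1) = \frac12 + \frac1n$.

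For the lower bound put $k = \lfloor n/2 \rfloor$ and let $w \ge 1$. There
are at least $q^{wk(n-k)}$ lattices $L_0 \sub L$ with
$L/L_0 \cong (\CO/\pi^w\CO)^k$, and no two of them are homothetic. For
such a lattice, the ring $M_0 = \End_\CO(L_0)$ has volume $1$ and
satisfies $\pi^wM_0 \sub M \sub \pi^{-w}M_0$.

Let $B \in \pi^{-2w}M_0$. The submodule $\CO + \pi^wM_0$ of $M$ has
colength $wd$. It is mapped by $\ad B$ into the trace zero part of
$\pi^{-w}M_0$, whose image modulo $M$ has length $wd$. Hence
$D(B) \le 2wd$.

Let $U(L_0) \sub \g(F)$ be the image of the set of $\pi^{-2w}A$, where
$A \in M_0$ and the characteristic polynomial of $A$ is irreducible modulo
$\pi$. Its volume is $cq^{2wd}$, with $c > 0$ depending only on $n$ and
$q$. For such $A$, the ring $\CO[A]$ is the ring of integers of a field of
degree $n$ over $F$. So every lattice that is stable under $A$ is
homothetic to $L_0$. If a lattice is stable under $A+b$ for a scalar $b$,
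then $b$ is integral, and the lattice is stable under $A$. It follows that
the sets $U(L_0)$ are pairwise disjoint, and so
\[
Z_F(1+s/2) \ge c\,q^{w(k(n-k) - sd)} \qquad \text{for all } w \ge 1 .
\]
Thus $Z_F(1+s/2)$ is infinite for $0 < s < k(n-k)/d$, as required.
\end{proof}

\section{Proof of Theorem \ref{thm:global}} \label{sec:global}

Let $n \ge 3$. We need an estimate for $\SL_n(\ZZ_p)$ that is uniform in
$p$, so we can no longer pass to an open subgroup. We combine Clifford
theory with the orbit method, in the spirit of \cite{AKOV2}. In this
section $\CO = \ZZ_p$ and $G = \GL_n(\ZZ_p)$, and implied constants depend
only on $n$ and $s$.

\begin{prop} \label{prop:compare}
Let $s > 0$ and $p > n^2$. Then
\[
\zeta_{\SL_n(\ZZ_p)}(s) - 1 \ll Z_{\QQ_p}(1+s/2) - 1 .
\]
\end{prop}

We use three known facts. Let $R$ be a $\ZZ_p$-algebra with
$pM \sub R \sub M$, let $J$ be its Jacobson radical, and put
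$\bar R = R/J$. We have $J^n \sub pM \sub J$. As $p > n^2$, the
exponential series gives a bijection from $J$ to $1+J$, so $1+J$ is a
torsion-free analytic pro-$p$ group of dimension less than $p$.

\begin{enumerate}
\item[(a)] The irreducible characters of $1+J$ correspond bijectively to
its orbits $\Omega$ on the characters of the additive group $J$. The
character attached to $\Omega$ is
$\exp X \mapsto |\Omega|^{-1/2}\sum_{\theta \in \Omega}\theta(X)$. See
\cite{GS}.
\item[(b)] An $R^\times$-invariant irreducible character of $1+J$ extends
to $R^\times$. Indeed, the obstruction has $p$-power order, by
\cite[Cor.~8.16, Thm.~11.31]{Is}. On the other hand $\bar R^\times$ is a
product of general linear groups in characteristic $p \ge 5$, so its Schur
multiplier has order prime to $p$, see \cite{St}.
\item[(c)] There is a bijection from $\Irr(\bar R^\times)$ to the
conjugacy classes of $\bar R^\times$ with the following properties. If
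$\varphi$ corresponds to the class of $a$, then
$\varphi(1)^2 \gg [\bar R : C_{\bar R}(a)]$, and $\varphi$ is linear when
$a$ is central. This is read off from Green's parametrization and degree
formula, see \cite[Ch.~IV, (2.7), (6.7)]{Mac}.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:compare}]
\emph{Step 1: reduction to an invariant character.} For a character
$\theta$ of $J$ put
\[
S(R,\theta) = \{X \in R \mid \theta([X,J]) = 1\}.
\]
This is a subalgebra, since $[XY,Z] = [X,YZ] + [Y,ZX]$. Its unit group is
the stabilizer of $\theta$ in $R^\times$. So the character $\eta$ attached
by (a) to the orbit of $\theta$ satisfies
$\eta(1)^2 = [J : J \cap S(R,\theta)]$, and its inertia group in
$R^\times$ is $(J + S(R,\theta))^\times$.

Call $(R,\theta)$ \emph{admissible} if $R = J + S(R,\theta)$ and there is
a chain $M = R_0 \supseteq \dots \supseteq R_t = R$, with radicals
$pM = J_0 \sub \dots \sub J_t = J$, such that
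\begin{equation} \label{e:chain}
R_{j+1} = J_j + S(R_j,\theta|_{J_j}) \qquad (0 \le j < t).
\end{equation}
Any character of $M$ determines, by iterating \eqref{e:chain} until the
chain becomes constant, an admissible pair. This assignment commutes with
the action of $G$, and every extension of $\theta$ to $M$ gives back
$(R,\theta)$.

Let $\chi \in \Irr(G)$. Choose an irreducible constituent of $\chi$ on
$1+J_0$, pass to the Clifford correspondent on its inertia group
$R_1^\times$, choose a constituent of that on $1+J_1$, and so on. By the
character formula in (a), each orbit so obtained restricts into the
previous one. The process stops at an admissible pair $(R,\theta)$. By (b)
and Gallagher's theorem,
\begin{equation} \label{e:induced}
\chi = \Ind_{R^\times}^G(\hat\eta\varphi), \qquad
\chi(1) = [G:R^\times]\,\eta(1)\,\varphi(1),
\end{equation}
where $\hat\eta$ is a fixed extension of $\eta$ and
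$\varphi \in \Irr(\bar R^\times)$. We fix one pair in each $G$-orbit of
admissible pairs, and for each $\chi$ a triple $(R,\theta,\varphi)$ as in
\eqref{e:induced} whose pair is among those fixed.

\smallskip

\emph{Step 2: attaching a matrix to $\chi$.} Write $S = S(R,\theta)$. It
maps onto $\bar R$ with kernel its radical $S \cap J$. By the Wedderburn
principal theorem for $\ZZ_p$-algebras, $S$ has a subalgebra $T$ that is a
product of matrix algebras over unramified extensions of $\ZZ_p$, with
$T/pT = \bar R$. Then $R = T+J$. As $[T,T] \cap pT = p[T,T]$, we have
$[T,R] \cap J = [T,J]$, and $\theta$ is trivial on this group. So $\theta$
extends to a character $\theta_0$ of $R$ that is trivial on $[T,R]$. We
fix $T$ and $\theta_0$ for each chosen pair.

Let $a \in \bar R$ represent the class that corresponds to $\varphi$ in
(c). By means of the trace forms, $a$ defines a character of $\bar R$, and
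hence of $R$. Let $\theta_a$ be its product with $\theta_0$. Extend
$\theta_a$ to a character $X \mapsto \psi(\tr B_\chi X)$ of $M$, where
$B_\chi \in \M_n(\QQ_p)/M$.

The radical of the form $\theta_a([X,Y])$ on $R$ contains $S \cap J$, and
it contains the preimage of $C_{\bar R}(a)$ in $T$. So its index in $R$ is
at most $\eta(1)^2[\bar R : C_{\bar R}(a)]$. Passing from $R$ to $M$
multiplies the index of the radical by at most $[M:R]^2$. Since
$[G:R^\times] \gg [M:R]$, we deduce from (c) and \eqref{e:induced} that
\begin{equation} \label{e:degree}
p^{D(B_\chi)} \ll \chi(1)^2 .
\end{equation}
If $D(B_\chi) = 0$, then $R = T = M$, $\eta$ is linear and $a$ is central,
so $\chi$ is linear.

We claim that distinct characters give matrices that are not conjugate.
Suppose that $g \in G$ carries $B_\chi$ to $B_{\chi'}$. The two admissible
pairs are then conjugate, hence equal, and $g$ fixes $\theta$. By
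\eqref{e:chain} and induction, $g$ lies in each $R_j^\times$, and so in
$S^\times = T^\times(1 + S \cap J)$. The group $1 + S \cap J$ fixes
$\theta_a$, and $T^\times$ fixes $\theta_0$. Hence $a$ and $a'$ are
conjugate in $\bar R^\times$. Thus $\varphi = \varphi'$ and
$\chi = \chi'$.

\smallskip

\emph{Step 3: summation.} Let $\mathcal X$ be the set of non-linear
$\chi \in \Irr(G)$ that are trivial on the scalars $1+p\ZZ_p$. For
$\chi \in \mathcal X$ we have $\tr B_\chi \in p^{-1}\ZZ_p$ and
$D(B_\chi) > 0$. Each element of $\g(\QQ_p)/\g(\ZZ_p)$ has exactly $p$
preimages in $\M_n(\QQ_p)/M$ with trace in $p^{-1}\ZZ_p$. Moreover, the
$G$-orbit of $B$ has size $[G : \CE(B)^\times] \gg p^{D(B)}$. So
\eqref{e:degree} and the claim give
\begin{equation} \label{e:GL}
\sum_{\chi \in \mathcal X} \chi(1)^{-s} \ll
p\,\big(Z_{\QQ_p}(1+s/2) - 1\big).
\end{equation}

Finally, $G$ is the direct product of the scalars $1+p\ZZ_p$ and the group
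$G_0$ of matrices whose determinant is a root of unity. The product of
$\SL_n(\ZZ_p)$ with the scalars in $G_0$ has index at most $n$ in $G_0$.
So each non-trivial $\rho \in \Irr(\SL_n(\ZZ_p))$ lies under some
$\chi \in \mathcal X$ with $\chi(1) \le n\rho(1)$, and each $\chi$ lies
over at most $n$ such $\rho$. Twisting $\chi$ by the characters of
$G_0/\SL_n(\ZZ_p)$ yields at least $(p-1)/n$ distinct central characters,
and hence at least that many members of $\mathcal X$ over $\rho$. The
proposition now follows from \eqref{e:GL}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
The lower bound follows from Theorem \ref{thm:local}, as $\SL_n(\ZZ)$ is
dense in $\SL_n(\ZZ_p)$. For the upper bound let
\[
s > \min\Big\{1,\ \frac12 + \frac1n + \frac1{n-1}\Big\}, \qquad
\sigma = 1 + \frac s2 .
\]
Since $n \ge 3$, we have $s > \frac12 + \frac1n$, that is,
$\sigma > \sigma_n$. By \cite[\S\S 4--5]{LL},
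\[
\zeta_{\SL_n(\ZZ)}(s) = \zeta_{\SL_n(\CC)}(s) \prod_p
\zeta_{\SL_n(\ZZ_p)}(s),
\]
where the first factor counts algebraic representations and converges for
$s > 2/n$. Each of the other factors is finite by Theorem \ref{thm:local}.
By Proposition \ref{prop:compare}, it remains to show that
$\sum_p (Z_{\QQ_p}(\sigma) - 1)$ converges.

Put $c_i = \nu_i + \sigma D_i$, which is positive by Corollary
\ref{cor:data}. For all but finitely many $p$, the data $(Y,E_i)$ have
good reduction. Integrating over the fibres of $Y(\ZZ_p) \to Y(\FF_p)$, as
in Denef's formula \cite[Thm.~3.1]{De}, we obtain
\[
Z_{\QQ_p}(\sigma) = p^{-d}\sum_{\mathcal I} N_{\mathcal I}(p)
\prod_{i \in \mathcal I} \frac{(p-1)p^{-c_i}}{1-p^{-c_i}} .
\]
Here $\mathcal I$ runs over sets of indices, and
$N_{\mathcal I}(p) \ll p^{d-|\mathcal I|}$ is the number of points of
$Y(\FF_p)$ that lie on $E_i$ precisely for $i \in \mathcal I$. The terms
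in which $D_i = 0$ for all $i \in \mathcal I$ add up to the volume of the
set where $D = 0$, which is $1$. Each other term is $O(p^{-c_i})$ for some
$i$ with $D_i > 0$. So it suffices to prove that $c_i > 1$ whenever
$D_i > 0$.

Write $c_i = sD_i/2 - \mu_i$, where $\mu_i = -\nu_i - D_i$ is an integer.
Letting $\sigma$ tend to $\sigma_n$ in Corollary \ref{cor:data} gives
\[
\mu_i \le \Big(\frac14 + \frac1{2n}\Big)D_i .
\]
If $s > \frac12 + \frac1n + \frac1{n-1}$, then $c_i > D_i/(2(n-1)) \ge 1$.
Otherwise $s > 1$. As $n \ge 3$, we have $\mu_i < D_i/2$, and as $D_i$ is
even, this means that $\mu_i \le D_i/2 - 1$. So again $c_i > 1$.
\end{proof}

\begin{rem} \label{rem:limit}
The upper bound in Theorem \ref{thm:local} is attained for $n = 2$, but
not for $n = 3$ or $4$. One source of loss is the following. Let $n$ be
even and let $B = \pi^{-r}A$, where $A$ is nilpotent with all Jordan
blocks of size $2$. Then
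\[
D(B) = n|\lambda(B)| = \Delta(\lambda(B)) = rn^2/2 ,
\]
so neither lower bound for $D(B)$ can be improved. However, the proof of
Proposition \ref{prop:split} treats all matrices with the same $\lambda$
as if their orbits were this small. We do not know whether
$\alpha(\SL_n(\CO))$ and $\alpha(\SL_n(\ZZ))$ tend to $\frac14$ as
$n \to \infty$.
\end{rem}

\end{document}
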